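\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\Adeles}{\mathbf{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Qpbar}{\overline{\QQ}_p}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\AI}{AI}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
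\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Period Relations for Artin Twists of\\Automorphic $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We establish base change for regular algebraic cuspidal representations of $\GL(2n)$ of symplectic type from a totally real field $F$ to a class of non-normal extensions of arbitrary signature. With its help we extend the period relations for their standard $L$-functions from twists by characters to twists by a large class of Artin representations. This class contains all representations, solvable or not, which become abelian over a CM field, and all representations induced from representations of odd order over CM fields. The relations involve only $[F:\QQ]+1$ periods and are Galois equivariant.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $F$ be a totally real field of degree $r_F$, and let $\Pi$ be a regular algebraic cuspidal automorphic representation of $\GL_{2n}(\Adeles_F)$ with a Shalika model. Theorem A of Januszewski \cite{Jan} describes the critical values of the twists of $\Pi$ by finite order characters $\chi$ in terms of $2^{r_F}$ periods:
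\begin{equation}\label{eq:known}
L(\tfrac12+j,\Pi\otimes\chi)\;\in\;(2\pi i)^{jnr_F}\,\GG(\chi)^n\,\Omega_{(-1)^j\sgn\chi}\cdot\QQ(\Pi,\chi).
\end{equation}
Here $\GG(\chi)$ is a Gauss sum. Jiang, Sun and Tian \cite{JST} removed an assumption on archimedean test vectors from the proof and treated balanced weights over all number fields. This line of work was completed by Jiang, Liu, Sun and Tian \cite{JLST}.

Deligne's Conjecture \cite{Del79} predicts more. The periods in \eqref{eq:known} should be monomials in $r_F+1$ numbers, and the same numbers should govern the twist of $\Pi$ by every Artin representation. We prove this for the following representations.

A {\em cyclic tower} is an extension obtained by a finite succession of cyclic extensions. We call an Artin representation $\rho$ of $\Gal(\overline F/F)$ {\em admissible} if it is an integral linear combination of representations $\ind_K^F\tau$, where $K$ is a cyclic tower over an arbitrary totally real extension of $F$, and the image of $\tau$ has a normal Sylow $2$-subgroup. This includes (cf.\ Proposition \ref{prop:examples})
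\begin{itemize}
\item every $\rho$ which becomes abelian over some CM field,
\item every $\rho$ which becomes nilpotent over some totally real field,
\item every $\ind_K^F\tau$ with $K$ a CM field or a solvable Galois extension of $F$, and with $\tau$ having image of odd order.
\end{itemize}
We call $\Pi$ {\em primitive} if one of its $p$-adic Galois representations is irreducible on every open subgroup. This excludes induced representations, such as CM forms for $n=1$.

\begin{introtheorem}\label{thm:A}
Let $\Pi$ be a primitive regular algebraic cuspidal representation of $\GL_{2n}(\Adeles_F)$ with a Shalika model, and suppose that $L(s,\Pi)$ has a non-central critical point. There are non-zero periods $\Omega(\Pi)$ and $\omega_v(\Pi)$, $v\mid\infty$, with the following property. For every admissible $\rho$ the function $L(s,\Pi\otimes\rho)$ is meromorphic on $\CC$, and at every non-central critical point $\frac12+j$ of $L(s,\Pi)$,
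\begin{equation}\label{eq:main}
\frac{L(\frac12+j,\Pi\otimes\rho)}
{(2\pi i)^{jnr_F\dim\rho}\;\GG(\det\rho)^n\;\Omega(\Pi)^{\dim\rho}\prod_{v\mid\infty}\omega_v(\Pi)^{d_v(j,\rho)}}
\;\in\;\QQ(\Pi,\rho).
\end{equation}
Here $d_v(j,\rho)$ is the multiplicity of $(-1)^{j+1}$ as an eigenvalue of complex conjugation at $v$. The quotient \eqref{eq:main} is $\Aut(\CC)$-equivariant in $(\Pi,\rho)$.

The same holds at a critical centre if $\rho$ has a decomposition \eqref{eq:decomp} in which no factor with negative exponent vanishes there.
\end{introtheorem}

The finitely many ramified Euler factors are specified in section \ref{sec:L}. The proof compares the Shalika periods of $\Pi$ with those of its base changes, including non-solvable ones (Theorem \ref{thm:coherent}). Together with a theorem of Chen \cite{Chen}, Theorem \ref{thm:A} gives Deligne's Conjecture, with the motivic periods, for admissible twists of odd symmetric powers of modular forms (Corollary \ref{cor:sym}).

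For $n=1$ the factorization of periods over the real places is a problem of Shimura, studied by Harris \cite{Har93}, Hida \cite{Hida} and Yoshida \cite{Yos}. The use of quadratic base change to produce relations between periods comes from this work. Also for $n=1$, Bouganis and Dokchitser \cite{BD} treated Artin twists in false Tate curve towers, and Virdol \cite{Vir} treated totally real base change. Like Virdol, we follow Taylor \cite{Tay} in combining potential automorphy with Brauer induction.

The main new ingredient is a case of non-normal base change.

\begin{introtheorem}\label{thm:B}
Let $\Pi$ be a primitive regular algebraic cuspidal representation of $\GL_{2n}(\Adeles_F)$ with a Shalika model. Let $L/F$ be a cyclic tower and $K$ an intermediate field such that $L/K$ is Galois of odd degree. Then there is a cuspidal representation $\Pi_K$ of $\GL_{2n}(\Adeles_K)$ with a Shalika model which is the local base change of $\Pi$ at all archimedean places and above all places unramified in $L$ and for $\Pi$.
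\end{introtheorem}

The field $K$ may have any signature and need not be a cyclic tower over a totally real field. The classical result of this kind is the non-normal cubic lift for $\GL(2)$ of Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS}. Theorem \ref{thm:B} enlarges the class of twists, and it also makes the period relations exact. For an extension of odd prime degree $\ell$, cyclic base change gives the expected relation only after taking $\ell$-th powers, and we remove this ambiguity with a non-normal field.

By Arthur and Clozel \cite{AC}, $\Pi_L$ descends to $K$. The difficulty is that the Satake parameters of a descent are known only up to roots of unity at places which do not split in $L$. One normally fixes these by attaching a Galois representation to the descent, and over $K$ no such construction is available. Instead we descend all members of a Taylor--Wiles family, and interpolate the descents in the cohomology of $\GL_N$ over $K$. The unknown roots of unity are constant on an irreducible component, whereas congruent Frobenius eigenvalues are permuted by monodromy. This forces the roots of unity to agree.

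The argument draws on several known ideas. Newton and Thorne \cite{NT} propagate functoriality along components of eigenvarieties. The patching of complexes is due to Calegari and Geraghty \cite{CG}, and we use it in the manner of Khare and Thorne \cite{KT}. To create congruent eigenvalues we tensor with an induced character, a device of Harris \cite{Har09}.

Theorem \ref{thm:A} falls short of the full prediction. It does not cover all Artin representations, nor all solvable ones, because our method does not determine the sign left by a descent of even degree. It says nothing about imprimitive $\Pi$, or about weights whose only critical point is the centre. For general $\Pi$ we do not identify the $r_F+1$ periods with motivic ones.

The first three sections prove Theorem \ref{thm:B} and are independent of special values. Sections \ref{sec:artin} and \ref{sec:proof} prove Theorem \ref{thm:A}, and the last section compares it with Deligne's Conjecture.

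\section*{Notation}

We write $G_K$ for the absolute Galois group of a number field $K$, and identify finite order Hecke characters with characters of $G_K$ so that $L$-functions agree. The field $\QQ(\Pi,\rho)$ is generated by the field of rationality of $\Pi$ and the character of $\rho$. All $L$-functions are taken without archimedean factors. Gauss sums are normalized as in \cite{JST}. If $u_\sigma\in\widehat\ZZ^\times$ is the value of the cyclotomic character at $\sigma\in\Aut(\CC)$, then
\begin{equation}\label{eq:gauss}
\sigma(\GG(\chi))\;=\;{}^\sigma\chi(u_\sigma)\,\GG({}^\sigma\chi).
\end{equation}

The multiset of Satake parameters of $\pi$ at $w$ is $A_w(\pi)$. Powers and scalar multiples of multisets are taken elementwise. The {\em base change} $\pi_{K'}$ of $\pi$ to an extension $K'$, if it exists, is the isobaric representation with $A_{w'}(\pi_{K'})=A_w(\pi)^{f(w'/w)}$ for almost all $w'\mid w$. It is unique by \cite{JS81}.

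A cuspidal $\pi$ is {\em $\eta$-symplectic} if the partial $L$-function of $\wedge^2\pi\otimes\eta^{-1}$ has a pole at $s=1$. This is equivalent to the existence of a Shalika model with character $\eta$, and implies $\pi\cong\pi^\vee\otimes\eta$. Throughout, $\Pi$ is a primitive regular algebraic $\eta$-symplectic cuspidal representation of $\GL_{2n}(\Adeles_F)$. The sign $\eta_v(-1)$ is independent of $v\mid\infty$ (cf.\ section 5 of \cite{Jan}).

Whenever we choose a prime $p$, we also fix an isomorphism $\CC\cong\Qpbar$, and congruences refer to it. For a regular algebraic polarizable cuspidal $\pi$ over a totally real or CM field, $r(\pi)$ is its $p$-adic Galois representation \cite[Theorem 2.1.1]{BLGGT}, and $\bar r(\pi)$ is the semisimplified reduction. Irreducible means absolutely irreducible. Groups of odd order are solvable by the theorem of Feit and Thompson.

\section{Base change and descent}

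\subsection{Cyclic extensions}

We use the following results of \cite[Chapter 3]{AC} for a cyclic extension $K'/K$ of prime degree. Every isobaric $\pi$ has a base change, given at every place by restriction of Langlands parameters (cf.\ \cite[Lemma VII.2.6]{HT}). If $\pi$ is cuspidal, so is $\pi_{K'}$, unless $\pi\cong\pi\otimes\xi$ for a non-trivial character $\xi$ of $\Gal(K'/K)$. Every Galois invariant cuspidal representation over $K'$ is a base change. Its preimages are cuspidal and form a torsor under the characters of $\Gal(K'/K)$. Finally there is an automorphic induction $\AI_{K'/K}$.

\begin{lemma}\label{lem:descent}
Let $L/K$ be Galois of odd degree, and let $c$ be an automorphism of $L$ with $c^2=1$ which commutes with $\Gal(L/K)$. Let $\nu=\nu^c$ be a Hecke character of $K$. Suppose that $\Sigma$ is a $\Gal(L/K)$-invariant cuspidal representation over $L$ with $\Sigma^c\cong\Sigma^\vee\otimes\nu_L$. Then there is a unique isobaric $\pi$ over $K$ with
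$$
\pi_L\cong\Sigma,\qquad \pi^c\cong\pi^\vee\otimes\nu,
$$
and $\pi$ is cuspidal.
\end{lemma}

\begin{proof}
In prime degree, $\pi\mapsto(\pi^c)^\vee\otimes\nu$ is an involution of the torsor of descents which inverts the acting group. That group has odd order, so there is exactly one fixed point. In general choose $K_1\subseteq L$ cyclic of prime degree over $K$. By induction there is a unique solution over $K_1$. Being unique, it is $\Gal(K_1/K)$-invariant, and the first case applies to it.
\end{proof}

We call $\pi$ the {\em canonical descent} of $\Sigma$.

\begin{lemma}\label{lem:type}
Let $K'/K$ be a cyclic tower, and let $\pi\cong\pi^\vee\otimes\nu$ be cuspidal with $\pi_{K'}$ cuspidal. Then $\pi$ is $\nu$-symplectic if and only if $\pi_{K'}$ is $\nu_{K'}$-symplectic.
\end{lemma}

\begin{proof}
We may assume $K'/K$ cyclic. Over either field exactly one of the partial $L$-functions of $\wedge^2\otimes\nu^{-1}$ and $\Sym^2\otimes\nu^{-1}$ has a pole at $s=1$, and by Shahidi \cite{Sha} none of their finite order twists vanishes there. Each $L$-function over $K'$ is the product of the twists of the corresponding one over $K$. So the pole persists.
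\end{proof}

\subsection{Consequences of primitivity}

\begin{lemma}\label{lem:primitive}
\begin{itemize}
\item[(a)] If $\Pi_K$ exists and is cuspidal, then so is its base change to any cyclic tower over $K$.
\item[(b)] For every finite $L/F$ there are infinitely many $p$ such that $\bar r(\Pi)$ is irreducible on $G_{L(\zeta_p)}$.
\item[(c)] Every totally real extension of $F$ lies in a totally real Galois extension $F'/F$ for which $\Pi_{F'}$ exists and is regular algebraic and cuspidal.
\item[(d)] For any such $F'$ and any $F\subseteq F_1\subseteq F'$ with $F'/F_1$ solvable, $\Pi_{F_1}$ exists. It is regular algebraic, cuspidal, primitive and $\eta_{F_1}$-symplectic, and has the archimedean components of $\Pi$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) A non-trivial self-twist of $\Pi_K$ would make every $r(\Pi)$ reducible on an open subgroup.

(b) Consider a Galois representation of $\Pi$ which is irreducible on all open subgroups. The identity component of the Zariski closure of its image spans the matrix algebra, so the trace vanishes identically on no component. By \cite{Ser} the places with vanishing Frobenius trace have density zero. This set of places is essentially independent of $p$, so no $r(\Pi)$ is induced from a proper open subgroup.

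By \cite[Theorem 1.7]{PT}, $r(\Pi)$ is irreducible for a set of primes $p$ of positive density. Its restriction to an open normal subgroup is multiplicity free, since the Hodge--Tate weights are distinct. By Clifford theory that restriction is therefore irreducible. Now apply \cite[Proposition 5.3.2]{BLGGT} over $L$: for $p$ in a set of density one, irreducible constituents of a regular compatible system have irreducible reduction on $G_{L(\zeta_p)}$.

(c) A pure, regular, totally odd polarized compatible system becomes a direct sum of automorphic ones over a totally real field, which may be taken Galois over $F$ \cite[Theorem 2.1]{PT}. We apply this over the Galois closure of the given field. By primitivity there is only one summand.

(d) Existence is solvable descent \cite[Lemma 2.2.2]{BLGGT}. The archimedean components are determined by the Hodge--Tate weights. By Brauer's theorem $1=\sum n_i\ind_{F_i}^F\chi_i$, with $F'/F_i$ nilpotent and $\chi_i$ a character of $\Gal(F'/F_i)$. The partial $L$-function of $\wedge^2\Pi\otimes\eta^{-1}$ factors accordingly. No factor vanishes at $s=1$ by \cite{Sha}, so one of them has a pole. Lemma \ref{lem:type} shows that $\Pi_{F'}$ is $\eta_{F'}$-symplectic, and then gives the claim for $F_1$.
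\end{proof}

\section{Descent along Taylor--Wiles families}

\subsection{Statement}

Let $E$ be a CM field with maximal totally real subfield $E^+$. Let $L_0/E^+$ be a cyclic tower not containing $E$, and $K_0$ an intermediate field with $L_0/K_0$ Galois of odd degree. In this section $K=K_0E$ and $L=L_0E$, the element $c$ generates $\Gal(L/L_0)$, and $\tilde L$ is the Galois closure of $L/E^+$.

Let $\Sigma$ be a regular algebraic cuspidal representation of $\GL_N(\Adeles_E)$ with $\Sigma^c\cong\Sigma^\vee$, and let $p$ be a prime. We assume:
\begin{itemize}
\item[(H1)] $p>2N+2$, $p\nmid[\tilde L:E]$, $\zeta_p\notin E$, and $\bar r:=\bar r(\Sigma)$ is irreducible on $G_{\tilde L(\zeta_p)}$.
\item[(H2)] $E/E^+$ is unramified at all finite places, and $4\mid[E^+:\QQ]$. The representation $\Sigma$ is unramified above $p$. The places above $p$ and those where $\Sigma$ ramifies are split over $E^+$.
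\end{itemize}
If $\Sigma'$ is regular algebraic, conjugate self-dual and cuspidal with residual representation $\bar r$, then $\Sigma'_L$ is cuspidal by (H1). We write $\Sigma'^\flat$ for its canonical descent to $K$, taken with $\nu=1$.

Let $u\nmid p$ be a place of $E$ at which $\Sigma$ is unramified. Suppose that the place of $E^+$ below it, also denoted $u$, splits in $E$ and is unramified in $\tilde L$. Let $w$ be a place of $K$ of degree one over $u$, and $f$ its residue degree in $L$.

\begin{proposition}\label{prop:monodromy}
Write $A_u(\Sigma)=\{a_1,\dots,a_N\}$. There are $z_1,\dots,z_N\in\mu_f$ such that
$$
A_w(\Sigma^\flat)\;=\;\{z_1a_{\sigma(1)},\dots,z_Na_{\sigma(N)}\}
$$
for every permutation $\sigma$ satisfying $a_{\sigma(i)}\equiv a_i$ for all $i$.
\end{proposition}

The proof occupies the rest of the section. Let $\OO$ be the ring of integers of a large finite extension of $\QQ_p$. We assume that it contains $\mu_f$ and the square roots of all integers prime to $p$. We rescale Frobenius and Hecke polynomials so that their roots are Satake parameters.

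\subsection{The unitary group}

By (H2) and \cite{Lab}, $\Sigma$ comes from a definite unitary group over $E^+$ which is quasi-split at all finite places. Let $T$ be a finite set of places split in $E$. We let it contain $u$, the places above $p$, those below the ramification of $\Sigma$, and an auxiliary place used to make the level sufficiently small. The level is hyperspecial at $u$, above $p$ and outside $T$.

We consider polarized deformations of $\bar r$, framed at $T$. They are required to be crystalline of the weight of $\Sigma$ above $p$, and unramified at $u$ and outside $T$. The unramified lifting ring at $u$ is $\OO[[X_{ij}]]$, with universal Frobenius $\Phi_0+(X_{ij})$. We choose the lift $\Phi_0$ so that congruent eigenvalues of it are equal.

An irreducible finite subgroup of $\GL_N(\overline{\mathbf F}_p)$ is adequate when $p\geq2N+2$, by the appendix to \cite{Tho12}. The Taylor--Wiles construction in the proof of \cite[Theorem 6.8]{Tho12} (see also \cite{Tho17}) therefore applies. It gives integers $g,h$, a complete local Noetherian $\OO$-algebra $R_\infty$, and the following data for each $m\geq1$.

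\begin{itemize}
\item[(TW1)] There is a set $Q_m$ of $g$ places $q\notin T$ of $E^+$, split in $E(\zeta_{p^m})$. Each comes with a place $\tilde q$ of $E$ and an eigenvalue, of multiplicity $k$ say, of the semisimple element $\bar r(\mathrm{Frob}_{\tilde q})$.

Let $U_0(q)$ be the parahoric subgroup with Levi $\GL_{N-k}\times\GL_k$. The determinant of the second block maps it onto the maximal $p$-quotient $\Delta_q$ of the multiplicative group of the residue field, with kernel $U_1(q)$. The commutative Hecke algebra of positive elements of the Levi acts compatibly at both levels. Let $\mathfrak n_q$ be its maximal ideal which assigns the chosen eigenvalue to the second block and the other eigenvalues to the first.

\item[(TW2)] Put $\Delta_m=\prod_{q\in Q_m}\Delta_q$ and $S_m=\OO[\Delta_m]$. Let $M_m$ be the module of algebraic modular forms of level $U_1(Q_m)$, localized at $\bar r$ and at the $\mathfrak n_q$. It is free over $S_m$, and $M_m\otimes_{S_m}\OO$ is the corresponding module at the original level.

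\item[(TW3)] The ring $R_\infty$ has dimension $1+g+h$ and has the form $R'[[X_{ij}]]$, with $X_{ij}$ as above. It surjects onto the framed deformation ring of level $Q_m$. Thereby it acts on $M_m[[y]]$, where $y=(y_1,\dots,y_h)$ are the framing variables, and its image contains $S_m[[y]]$.
\end{itemize}

We may also require that {\em every $q\in Q_m$ splits completely in $\tilde L$.} Indeed, in \cite[Proposition 4.4]{Tho12} the places are found by Chebotarev's theorem. A non-zero dual Selmer class stays non-zero on $G_{E(\zeta_{p^m})}$, and adequacy produces an element of this group which detects it. The class also stays non-zero on $G_{\tilde L(\zeta_{p^m})}$, whose index is prime to $p$. The image of this subgroup is $\bar r(G_{\tilde L(\zeta_p)})$, because the latter is adequate by (H1) and so has no quotient of order $p$. Hence the detecting element can be taken in $G_{\tilde L(\zeta_{p^m})}$.

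For a character $\chi$ of $\Delta_m$, every system of eigenvalues in $M_m\otimes_\chi\Qpbar$ belongs by \cite{Lab} to a conjugate self-dual cuspidal $\Sigma'$ with the weight of $\Sigma$ and residual representation $\bar r$. We say that $\Sigma'$ has {\em type} $(m,\chi)$.

\subsection{Cohomology over $K$}

Let $T'$ be the set of places of $K$ above $T\setminus\{u\}$ or above a place which ramifies in $\tilde L/E^+$. At $T'$ the parameters of all the representations $\Sigma'_L$ are trivial on fixed higher ramification groups. So the conductors of the $\Sigma'^\flat$ at $T'$ are bounded independently of the type. We fix a neat level $U\subseteq\GL_N(\widehat\OO_K)$, maximal outside $T'$, such that all $\Sigma'^\flat$ have $U_{T'}$-fixed vectors.

The $\Sigma'^\flat$ have a common archimedean component, which is cohomological. Let $\VV$ be an $\OO$-lattice in the corresponding local system on
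$$
X_U\;=\;\GL_N(K)\backslash\GL_N(\Adeles_K)/\RR_{>0}\,U_\infty U,
$$
where $U_\infty$ is maximal compact. Let $\TT$ be the polynomial algebra over $\OO$ on the standard Hecke operators at the places $w'\notin T'$, and let $H_{w'}\in\TT[Y]$ be the Hecke polynomials. At level $Q_m$ we omit the operators above $Q_m$. A given operator is omitted for only finitely many $m$.

At the places of $K$ above $\tilde q$ we use the subgroup $U_0(q)$ and the ideal $\mathfrak n_q$. At those above $\tilde q^c$ we use their images under the inverse transpose. This defines a level $U_{0,m}\subseteq U$. The product of the local maps to $\Delta_q$ gives a surjection $U_{0,m}\to\Delta_m$, with kernel $U_{1,m}$. Since $U$ is neat, $R\Gamma(X_{U_{1,m}},\VV)$ is a perfect complex of $S_m$-modules, with derived coinvariants $R\Gamma(X_{U_{0,m}},\VV)$. We define
$$
C_m\;=\;R\Gamma(X_{U_{1,m}},\VV)_{\mathfrak n}
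$$
to be its direct summand cut out by the ideals at the places above $Q_m$. This localization uses only local Hecke operators.

If $\Sigma'$ has type $(m,\chi)$, then $\Sigma'^\flat$ has the same components as $\Sigma'$ above $Q_m$, because these places split completely. Cuspidal cohomology injects into cohomology (cf.\ \cite{Clo}), and so
\begin{equation}\label{eq:occurs}
\text{the Hecke eigenvalues of $\Sigma'^\flat$ occur in }H^*(C_m\otimes^{\mathbf L}_\chi\Qpbar).
\end{equation}

\begin{lemma}\label{lem:lowering}
For $1\leq e\leq m$ there is a Hecke equivariant injection
$$
H^*(C_m\otimes^{\mathbf L}_{S_m}\OO/p^e)\;\to\;H^*(X_U,\VV/p^e).
$$
\end{lemma}

\begin{proof}
We remove one place above $Q_m$ from the level at a time. Let $V$ be the cohomology modulo $p^e$ with Iwahori level at that place. Its norm is $1$ modulo $p^e$, so by the Bernstein presentation the Iwahori--Hecke algebra over $\OO/p^e$ is the group algebra of $\ZZ^N\rtimes W$, with $W=S_N$ (cf.\ section 5 of \cite{KT}). Put $W'=S_{N-k}\times S_k$. Since $p>N$, the cohomology groups at parahoric and at maximal level are $V^{W'}$ and $V^W$. The Hecke algebra of the Levi acts on the former through $\OO[\ZZ^N]^{W'}$.

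Decompose $V=\bigoplus_tV_t$ according to the maximal ideals $t$ of $\OO[\ZZ^N]$. The ideal $\mathfrak n_q$ selects one orbit $W't_0$. The two blocks share no eigenvalue, so the stabilizer of $t_0$ in $W$ lies in $W'$. Hence the translates of $W't_0$ under $W/W'$ are disjoint, and $x\mapsto\sum_{\gamma\in W/W'}\gamma x$ embeds $(V^{W'})_{\mathfrak n_q}$ in $V^W$.
\end{proof}

\subsection{Passage to the limit}

Put $S=\OO[[\ZZ_p^g]]$, and choose generators of the $\Delta_q$ to obtain surjections $S\to S_m$. By Lemma \ref{lem:lowering} the minimal free models of the $C_m$ have bounded ranks. Choose bases of them and of the $M_m$. Represent the generators of $\TT$ by chain maps, and choose homotopies which express that they commute. For each $m$, lift to $R_\infty$ the generators of $S[[y]]$ and the coefficients of the Frobenius polynomials $P_{u'}$ at the unramified places $u'$ of $E$.

These data are described by countably many elements of the compact rings $S[[y]]$ and $R_\infty$. After passing to a subsequence of the indices $m$, they all converge. In the limit we obtain two objects.

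The first is a finite free $S[[y]]$-module $M_\infty$ with an action of $R_\infty$. The image $R$ of $R_\infty$ in $\End(M_\infty)$ is a finite torsion-free $S[[y]]$-algebra. So every irreducible component of $\Spec R$ dominates $\Spec S[[y]]$, and by (TW3) it is a component of $\Spec R_\infty$. We have polynomials $P_{u'}\in R[Y]$. By (TW2) there is a point $x_0:R\to\Qpbar$ above the augmentation of $S[[y]]$ at which they become the polynomials of $\Sigma$.

The second is a bounded complex $C_\infty$ of finite free $S$-modules on which $\TT$ acts up to homotopy. Let $B$ be the image of $S\otimes_\OO\TT$ in the endomorphism ring of $C_\infty$ in the derived category. It is finite over $S$.

\begin{lemma}\label{lem:fibres}
\begin{itemize}
\item[(a)] The extensions to $B$ of a continuous $\OO$-algebra homomorphism $s:S\to\Qpbar$ are the systems of eigenvalues in $H^*(C_\infty\otimes_s\Qpbar)$.
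\item[(b)] If $s$ is the augmentation, each of them belongs to an isobaric automorphic representation of $\GL_N(\Adeles_K)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) A system of eigenvalues factors through $B$. Conversely let $\mathfrak p=\ker s$, and suppose that a prime $\mathfrak q$ of $B$ above $\mathfrak p$ does not occur. By prime avoidance some $b\in\mathfrak q$ acts invertibly on $H^*(C_\infty\otimes_s\Qpbar)$. By Nakayama's lemma $b$ is a homotopy equivalence of $(C_\infty)_{\mathfrak p}$. Its inverse is integral over $S_{\mathfrak p}$, so $b$ is a unit of $B_{\mathfrak p}$. This is a contradiction.

(b) If $t\in\TT$ kills $H^*(X_U,\VV)$, then $t^2$ kills $H^*(X_U,\VV/p^e)$ for all $e$. For $m$ large, $C_\infty\otimes\OO/p^e$ and $C_m\otimes\OO/p^e$ coincide, together with the action of $t$. By Lemma \ref{lem:lowering}, $t^2$ kills $H^*(C_\infty\otimes\OO/p^e)$ for all $e$, and hence $H^*(C_\infty\otimes_S\OO)$. So the systems in question occur in $H^*(X_U,\VV)\otimes\Qpbar$. By Franke's theorem \cite{Fra} they are automorphic, and the cuspidal support gives an isobaric representation.
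\end{proof}

Let $\mathcal Z\subseteq\Spec(R\otimes_SB)$ be the closed subset defined by the following two conditions for every $w'\notin T'$. Here $u'$ is the place of $E$ below $w'$, and $w''$ is a place of $L$ above it.
\begin{itemize}
\item[(Z1)] The $f(w''/w')$-th powers of the roots of $H_{w'}$ are the $f(w''/u')$-th powers of the roots of $P_{u'}$.
\item[(Z2)] The roots of $H_{cw'}$ are the inverses of those of $H_{w'}$.
\end{itemize}
Both are polynomial identities between coefficients.

\begin{lemma}\label{lem:Z}
The finite map $\mathcal Z\to\Spec R$ is surjective. At every $\Qpbar$-point of $\mathcal Z$ above $x_0$ the polynomials $H_{w'}$ become those of $\Sigma^\flat$.
\end{lemma}

\begin{proof}
At a point above $x_0$, Lemma \ref{lem:fibres} gives an isobaric representation over $K$. Its base change to $L$ is $\Sigma_L$ by (Z1), and it is conjugate self-dual by (Z2). By Lemma \ref{lem:descent} it is $\Sigma^\flat$.

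For surjectivity it is enough to show that the image is dense. Consider the points $s$ of $S[[y]]$ given by a finite order character $\chi$ of $\ZZ_p^g$ and by values of $y$ in $p\OO$. They are Zariski dense, so the points $x$ of $R$ above them are dense in $\Spec R$. Fix such an $x$.

For large $m$ the point $s$ factors through $S_m[[y]]$. The commuting matrices acting on $M_m[[y]]\otimes_s\Qpbar$ converge to those acting on $M_\infty\otimes_s\Qpbar$. By continuity of roots, $x$ is the limit, along a subsequence, of systems of eigenvalues $x_m$. Each $x_m$ belongs to a representation $\Sigma_m$ of type $(m,\chi)$.

By \eqref{eq:occurs} the Hecke eigenvalues $\lambda_m$ of $\Sigma_m^\flat$ occur in $H^*(C_m\otimes_\chi\Qpbar)$. They are integral, and they lie in one finite extension of $\QQ_p$ because the ranks are bounded. We may thus assume that $\lambda_m$ converges to some $\lambda:\TT\to\Qpbar$.

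We claim that $\lambda$ occurs in $H^*(C_\infty\otimes_\chi\Qpbar)$. If not, some $t\in\TT\otimes\Qpbar$ with $\lambda(t)=0$ acts invertibly there, so its cone is acyclic. Acyclicity is an open condition on the differentials. Hence the cone of $t-\lambda_m(t)$ on $C_m\otimes_\chi\Qpbar$ is acyclic for large $m$, which is impossible.

Thus $(x,\lambda)$ is a point of $R\otimes_SB$. Conditions (Z1) and (Z2) hold for $(\Sigma_m,\Sigma_m^\flat)$ and pass to the limit.
\end{proof}

\subsection{Monodromy}

\begin{proof}[Proof of Proposition \ref{prop:monodromy}]
Let $\Spec D$ be an irreducible component of $\Spec R$ through $x_0$. It is a component of $\Spec R_\infty$, so $D=D'[[X_{ij}]]$ for a complete local domain $D'$ of characteristic $0$. Up to rescaling, $P_u$ is the characteristic polynomial of $\Phi_0+(X_{ij})$. By Hensel's lemma it has one factor over $D$ for each residual eigenvalue.

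We claim that the Galois group of $P_u$ over $\Frac D$ contains all permutations of the roots which preserve these factors. It suffices to check this over the fraction field of $\kappa[[X_{ij}]]$, where $\kappa$ is an algebraic closure of $\Frac D'$. Consider the variety over $\kappa$ of matrices with an ordering of their eigenvalues. It is finite and flat over the space of matrices, hence Cohen--Macaulay. It is smooth at the points above regular matrices, whose complement has codimension three. So it is normal. Its completed local ring at a point above $\Phi_0$ is therefore a domain. The stabilizer of that point in $S_N$ acts faithfully on it, with invariants $\kappa[[X_{ij}]]$. By the choice of $\Phi_0$ this proves the claim.

By Lemma \ref{lem:Z} there is an irreducible closed $Z\subseteq\mathcal Z$ which maps onto $\Spec D$. Choose a finite Galois extension of $\Frac D$ which contains the function field of $Z$ and the roots of $P_u$ and $H_w$. Let $\tilde D$ be the integral closure of $D$ in it, and extend $x_0$ to $\tilde x:\tilde D\to\Qpbar$. Number the roots $\tilde a_i$ of $P_u$ so that $\tilde x(\tilde a_i)=a_i$. By (Z1) the roots of $H_w$ are $z_i\tilde a_i$ with constants $z_i\in\mu_f\subseteq\OO$.

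For $\sigma$ in the Galois group, $\tilde x\circ\sigma$ defines a point of $Z$ above $x_0$. By Lemma \ref{lem:Z} we get $A_w(\Sigma^\flat)=\{z_i\,\tilde x(\sigma\tilde a_i)\}$. The claim now gives the proposition.
\end{proof}

\section{Base change to non-normal extensions}

We prove Theorem \ref{thm:B}. By Lemma \ref{lem:primitive}(a), $\Pi_L$ is cuspidal. Let $\pi$ be its canonical descent to $K$, taken with $c=1$ and $\nu=\eta_K$. It is $\eta_K$-symplectic by Lemma \ref{lem:type}. It has the required archimedean components, since archimedean places split in $L/K$.

Let $v$ be a finite place of $F$, unramified in $L$ and for $\Pi$. Let $w\mid v$ be a place of $K$, with residue degree $f$ in $L$. Then $\pi_w$ is unramified, and the multisets
$$
A=A_v(\Pi)^{f(w/v)},\qquad A'=A_w(\pi)
$$
satisfy $A^f=A'^f$. We must show that $A=A'$.

\subsection{An auxiliary induced representation}

Put $d=4nf$ and $N=2nd$, and let $L^{\rm g}$ be the Galois closure of $L/F$. By Lemma \ref{lem:primitive}(b) choose a prime $p>2N+2$ such that $\bar r(\Pi)$ is irreducible on $G_{L^{\rm g}(\zeta_p)}$. We also ask that $p$ is prime to $v$ and to $[L^{\rm g}:F]$, and that $F$ and $\Pi$ are unramified above $p$.

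Solvable extensions with finitely many prescribed completions exist, and can be taken linearly disjoint from a given field \cite[Lemma 4.1.2]{CHT}. So we can choose a CM field $E$, which is a cyclic tower over $F$, with a place $u\mid v$ that is split over $E^+$ and satisfies $E_u\cong K_w$. We also choose a totally real cyclic extension $M^+/E^+$ of degree $d$ such that $u$ splits completely in $M=M^+E$. We take $M$ linearly disjoint over $F$ from the compositum of $L^{\rm g}(\zeta_p)$ with the field cut out by $\bar r(\Pi)$. Let $u_1,\dots,u_d$ be the places of $M$ above $u$.

\begin{lemma}\label{lem:theta}
There is an algebraic Hecke character $\theta$ of $M$, unramified at each $u_k$ with value $t_k$ on a uniformizer, such that:
\begin{itemize}
\item[(i)] $\Sigma=\AI_{M/E}(\Pi_M\otimes\theta)$ is regular algebraic, conjugate self-dual and cuspidal, and $\bar r(\Sigma)$ is irreducible on $G_{L^{\rm g}E(\zeta_p)}$;
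\item[(ii)] the sets $t_k\mu_fA$, $1\leq k\leq d$, are pairwise disjoint;
\item[(iii)] for all $\alpha\in A$ and $y\in\mu_f$ there are two indices $k$ with $t_k\equiv y/\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
By \cite[Lemma 4.1.4]{CHT} there is an algebraic $\theta$ with $\theta\theta^c=\eta_M^{-1}$. This makes $\Sigma$ conjugate self-dual, and is preserved when we multiply $\theta$ by $\xi/\xi^c$. Taking $\xi$ algebraic with widely spaced infinity type makes $\Sigma$ regular and cuspidal. It is algebraic because $2n$ and $N$ are both even.

Next we take $\xi$ of finite order. Its components at finitely many places may be prescribed arbitrarily. So we can make $\theta$ unramified at the $u_k$, and multiply each $t_k$ by any root of unity. The $t_k$ and the elements of $A$ are $p$-adic units. Roots of unity of order prime to $p$ therefore give (iii), since $d=2\cdot2n\cdot f$. Suitable roots of unity of $p$-power order then give (ii) without affecting (iii).

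Finally take another place $u'\nmid2pv$ of $E$, split over $E^+$ and in $M$, at which $\Pi$ and $L^{\rm g}$ are unramified. We arrange that $\theta$ has order two on the units at one place above $u'$ and is unramified at the others. The $d$ conjugates of $\bar r(\Pi_M\otimes\theta)$ are then irreducible and pairwise non-isomorphic on $G_{L^{\rm g}M(\zeta_p)}$. Mackey's criterion completes (i).
\end{proof}

We now compose $E$ and $M$ with a solvable totally real extension of $E^+$. We choose it split at the place below $u$, linearly disjoint from all fields considered so far and from the field cut out by $\bar r(\Sigma)$, and such that (H2) holds. This is possible because $\Sigma$ is potentially unramified above $p$.

Proposition \ref{prop:monodromy} then applies to $LE/KE$ and to a place $\tilde w$ of $KE$ above $w$ and $u$. By the uniqueness in Lemma \ref{lem:descent},
$$
\Sigma^\flat\;=\;\AI_{KM/KE}(\pi_{KM}\otimes\theta_{KM}).
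$$
Hence
\begin{equation}\label{eq:blocks}
A_u(\Sigma)=\bigsqcup_k t_kA,\qquad A_{\tilde w}(\Sigma^\flat)=\bigsqcup_k t_kA'.
\end{equation}

\subsection{The roots of unity}

Let $a_i$ and $z_i$ be as in Proposition \ref{prop:monodromy}, and let $y\in\mu_f$. By Lemma \ref{lem:theta}(ii) and (iii), $A_u(\Sigma)$ contains two distinct elements $a,a'$ congruent to $y$. Suppose that $i\neq j$ and $a_i\equiv a_j\equiv y$. Choose a permutation $\sigma$ as in the proposition with $a_{\sigma(i)}=a$ and $a_{\sigma(j)}=a'$. Comparing $\sigma$ with $\sigma\circ(i\,j)$ gives
$$
\{z_ia,\,z_ja'\}\;=\;\{z_ia',\,z_ja\},
$$
and so $z_i=z_j$. We denote this common value by $z(y)$.

Fix $\alpha\in A$. For $x\in\mu_f$ let $m(x)$ and $m'(x)$ be the multiplicities of $x\alpha$ in $A$ and $A'$. Given $y\in\mu_f$, choose $k$ with $t_k\equiv y/\alpha$, and intersect \eqref{eq:blocks} with $t_k\alpha\mu_f$. By Lemma \ref{lem:theta}(ii) only the $k$-th block contributes. We find that
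\begin{equation}\label{eq:push}
\text{$m'$ is the push-forward of $m$ under }x\mapsto z(xy)\,x .
\end{equation}
This has two consequences. First, $\sum_x m'(x)^2\geq\sum_x m(x)^2$. Second, averaging \eqref{eq:push} over $y$ gives
$$
m'(x)\;=\;\frac1f\sum_{y\in\mu_f}m\big(x/z(y)\big).
$$
By strict convexity of the sum of squares, all the translates on the right equal $m'$. The function $z$ does not depend on $\alpha$, so $A'=\zeta A$ with $\zeta=z(1)$.

Both $A$ and $A'$ are stable under $a\mapsto\eta_K(\varpi_w)/a$. Therefore $\zeta A=\zeta^{-1}A$. As $\zeta$ has odd order, it is a power of $\zeta^2$, and $A'=\zeta A=A$. This proves Theorem \ref{thm:B}.\qed

\section{Artin twists}\label{sec:artin}

\subsection{Accessible fields}

We call the totally real fields $F_1$ of Lemma \ref{lem:primitive}(d) {\em good}. In particular $F$ is good. An extension $K$ of a good field $F_1$ is {\em accessible} if it has a Galois extension of odd degree which is a cyclic tower over $F_1$. By Theorem \ref{thm:B} applied to $\Pi_{F_1}$, the base change $\Pi_K$ then exists. It is cuspidal and $\eta_K$-symplectic, and its archimedean parameters are restricted from those of $\Pi$.

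A cyclic extension of an accessible field is accessible. If $F_1\subseteq K_1\subseteq K$ and $K/K_1$ is Galois of odd degree, then $K_1$ is accessible too. To see this, take the compositum of the conjugates over $K_1$ of the given extension of $K$.

We call $K$ {\em special} if $K_0\subseteq K\subseteq L$, where $K_0$ is a cyclic tower over a good field and $L/K_0$ is Galois with a normal Sylow $2$-subgroup $P$. Put $H=\Gal(L/K)$. Then $H\cap P$ is normal of odd index in $H$, and subnormal in the solvable group $\Gal(L/K_0)$. So
\begin{equation}\label{eq:special}
K'=L^{H\cap P}\ \text{ is Galois of odd degree over $K$ and a cyclic tower over $K_0$.}
\end{equation}
In particular special fields are accessible.

\subsection{Admissible representations}

\begin{lemma}\label{lem:decomp}
Every admissible $\rho$ can be written as
\begin{equation}\label{eq:decomp}
\rho\;=\;\sum_i n_i\ind_{K_i}^F\chi_i
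\end{equation}
with $n_i\in\ZZ$, special fields $K_i$ and finite order characters $\chi_i$.
\end{lemma}

\begin{proof}
It suffices to treat $\ind_K^F\tau$, with $K$ a cyclic tower over a totally real field $F_0$. Choose $F'\supseteq F_0$ as in Lemma \ref{lem:primitive}(c). By Brauer's theorem for $\Gal(F'/F_0)$ we have $1=\sum m_i\ind_{F_i}^{F_0}\xi_i$, with good fields $F_i$ and characters $\xi_i$. Multiply by $\ind_K^{F_0}\tau$ and apply Mackey's formula. This replaces $K$ by its composita with conjugates of the $F_i$, and $\tau$ by character twists of its restrictions. Their images still have normal Sylow $2$-subgroups. So we may assume that $F_0$ is good, and then Brauer's theorem for the image of $\tau$ gives \eqref{eq:decomp}.
\end{proof}

\begin{proposition}\label{prop:examples}
An Artin representation $\rho$ of $G_F$ is admissible if it becomes abelian over a CM field, or nilpotent over a totally real field.
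\end{proposition}

\begin{proof}
Let $J$ be that field. We may take it Galois over $F$. Let $J^+$ be its maximal totally real subfield. Brauer's theorem for $\Gal(J^+/F)$ and the projection formula reduce us to the case where $\Gal(J^+/F)$ is nilpotent. Then so is its central extension $\Gal(J/F)$.

In the first case $\rho$ factors through an extension of $\Gal(J/F)$ by an abelian group. The irreducible representations of such a group are induced from characters of subgroups containing the abelian kernel \cite[Theorem 6.22]{Isa}. The corresponding fields lie in $J$, and so are cyclic towers over $F$.

In the second case the complex conjugations generate a normal subgroup of the image of $\rho$. It is nilpotent and generated by involutions, so it is a $2$-group, and we may take for $J$ its fixed field. After the reduction the image of $\rho$ is an extension of a nilpotent group by a $2$-group. Hence it has a normal Sylow $2$-subgroup.
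\end{proof}

\subsection{The $L$-functions}\label{sec:L}

\begin{lemma}\label{lem:L}
If $\sum n_i\ind_{K_i}^F\chi_i=0$ with accessible fields $K_i$, then
$$
\prod_iL(s,\Pi_{K_i}\otimes\chi_i)^{n_i}\;=\;1 .
$$
\end{lemma}

\begin{proof}
The archimedean factors and almost all Euler factors cancel. So the product $Q(s)$ is a finite product of terms $(1-aq^{-s})^{\pm1}$. By the bounds of \cite{JS81} its zeros and poles lie strictly to the left of the central line. By the functional equations and the same bounds for the duals, they also lie strictly to the right of it. Hence there are none. For different rational primes the zero sets of the factors are arithmetic progressions with incommensurable differences. So the factors cancel for each prime separately, and $Q=1$.
\end{proof}

For $\rho$ as in \eqref{eq:decomp} we may therefore define
$$
L(s,\Pi\otimes\rho)\;=\;\prod_iL(s,\Pi_{K_i}\otimes\chi_i)^{n_i}.
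$$
This is meromorphic and has a functional equation. At almost all places it has the Euler factor of the tensor product of $\Pi$ and $\rho$.

Every critical point of $L(s,\Pi)$ is critical for each factor. In the unitary normalization a non-central critical point satisfies $s\geq1$ or $s\leq0$. By \cite{JS76} and the functional equation, every $L(s,\Pi_K\otimes\chi)$ with $K$ accessible is finite and non-zero there.

\section{Proof of the period relations}\label{sec:proof}

\subsection{Periods over accessible fields}

We view every quantity attached to $(\Pi,\rho)$ as the family of the corresponding quantities for $({}^\sigma\Pi,{}^\sigma\rho)$, $\sigma\in\Aut(\CC)$. By strong multiplicity one ${}^\sigma(\Pi_K)=({}^\sigma\Pi)_K$. For two families with $b_\sigma\neq0$, we write $a\sim b$ if $\sigma(a_1/b_1)=a_\sigma/b_\sigma$ for all $\sigma$. Let $\mathcal P$ be the abelian group of nowhere vanishing families modulo $\sim$. This group has torsion, so we cannot extract roots in it.

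The following is \cite[Theorem 1.1]{JST}. For the form with Galois equivariance see \cite{JLST}.

\begin{theorem}[Jiang--Sun--Tian, Jiang--Liu--Sun--Tian]\label{thm:JST}
Let $K$ be any number field. Let $\pi$ be a regular algebraic $\nu$-symplectic cuspidal representation of $\GL_{2n}(\Adeles_K)$ with balanced coefficient system. There are non-zero periods $\Omega(\pi,\nu,\varepsilon)$, indexed by the characters $\varepsilon$ of $\pi_0(K_\infty^\times)$, such that
$$
L(\tfrac12+j,\pi\otimes\chi)\;\sim\;(2\pi i)^{jn[K:\QQ]}\,\GG(\chi)^n\,\Omega(\pi,\nu,\sgn^j\chi_\infty)
$$
for all critical points $\frac12+j$ and all finite order characters $\chi$.
\end{theorem}

The coefficient system, of highest weight $\mu$, is balanced if some integer $j$ satisfies $-\mu_{\iota,n}\leq j\leq-\mu_{\iota,n+1}$ for all embeddings $\iota$. This holds for $\Pi$, since $\Pi$ has a critical point. For accessible $K$ it is inherited by $\Pi_K$, whose weight at $\iota$ is that of $\Pi$ at $\iota|_F$.

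By \eqref{eq:gauss} the class of $\GG(\chi)$ in $\mathcal P$ is multiplicative in $\chi$, and depends only on the restriction of $\chi$ to $\widehat\ZZ^\times$. Moreover $\det\ind_K^F\chi=\chi|_{\Adeles_F^\times}\cdot\det\ind_K^F1$. Absorbing the Gauss sum of $\det\ind_K^F1$ into the periods, we obtain classes $\Omega_K(\varepsilon)\in\mathcal P$ with
\begin{equation}\label{eq:overK}
L(\tfrac12+j,\Pi_K\otimes\chi)\;\sim\;(2\pi i)^{jn[K:\QQ]}\;\GG(\det\ind_K^F\chi)^n\;\Omega_K(\sgn^j\chi_\infty).
\end{equation}

\begin{lemma}\label{lem:relation}
If $\sum n_i\ind_{K_i}^F\chi_i=0$ with accessible fields $K_i$, then
$$
\prod_i\Omega_{K_i}(\chi_{i,\infty})^{n_i}=1\quad\text{in }\mathcal P.
$$
\end{lemma}

\begin{proof}
Take a non-central critical point $\frac12+j$, and twist the relation by a finite order character of $F$ of signature $\sgn^j$. All the $L$-values are non-zero, and their product is $1$ by Lemma \ref{lem:L}. In the product of the formulae \eqref{eq:overK} the powers of $2\pi i$ and the Gauss sums cancel.
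\end{proof}

\subsection{Factorization over the real places}

For a real place $w$ let $s_w$ be the sign character at $w$. For an Artin representation $\tau$ let $d_w(\tau)$ be the multiplicity of $-1$ as an eigenvalue of complex conjugation at $w$.

\begin{proposition}\label{prop:factor}
Let $K$ be accessible, and put $\omega_w=\Omega_K(s_w)/\Omega_K(1)$. Then
$$
\Omega_K(\varepsilon)\;=\;\Omega_K(1)\prod_{\varepsilon_w\neq1}\omega_w .
$$
\end{proposition}

\begin{proof}
Let $w_1\neq w_2$ be real places. Choose a quadratic extension $K'/K$, with character $\delta$, in which exactly these two become complex. Lemma \ref{lem:relation} applied to $\chi+\chi\delta=\ind_{K'}^K\chi_{K'}$ gives
$$
\Omega_K(\varepsilon)\,\Omega_K(\varepsilon s_{w_1}s_{w_2})\;=\;\Omega_{K'}(\varepsilon\circ N_{K'/K}).
$$
The right side is unchanged when $\varepsilon$ is multiplied by $s_{w_1}$. Hence the ratio $\Omega_K(\varepsilon s_{w_1})/\Omega_K(\varepsilon)$ is unchanged when $\varepsilon$ is multiplied by $s_{w_2}$. The formula follows.
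\end{proof}

For a virtual Artin representation $\tau$ of $G_K$ we put
$$
c_K(\tau)\;=\;\Omega_K(1)^{\dim\tau}\prod_{w\text{ real}}\omega_w^{d_w(\tau)}\;\in\;\mathcal P,
$$
so that $c_K(\chi)=\Omega_K(\chi_\infty)$ for characters. We call an extension $K'/K$ of accessible fields {\em coherent} if $c_{K'}(\tau)=c_K(\ind_{K'}^K\tau)$ for all $\tau$. Coherence is transitive. We have
$$
d_w(\ind\tau)\;=\;d_w(\ind1)\dim\tau+\sum_{w'\mid w\text{ real}}d_{w'}(\tau),
$$
so coherence amounts to the two conditions
\begin{itemize}
\item[(C1)] $c_{K'}(1)=c_K(\ind_{K'}^K1)$,
\item[(C2)] $\omega_{w'}=\omega_w$ for all real places $w'\mid w$.
\end{itemize}
If $K'/K$ is Galois, then $\omega_{w'}$ depends only on $w$. This follows from Lemma \ref{lem:relation}, because conjugate characters have the same induction.

\subsection{Cyclic extensions}

\begin{proposition}\label{prop:cyclic}
Every cyclic tower over an accessible field $K$ is coherent.
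\end{proposition}

\begin{proof}
We may assume that $K'/K$ is cyclic of prime degree $\ell$. Then $\ind1$ is the sum of the characters of $\Gal(K'/K)$, and Lemma \ref{lem:relation} gives (C1). Let $w'\mid w$ be real places.

Suppose first that $\ell=2$. Let $\chi$ be a quadratic character of $K'$ which is odd exactly at $w'$, and put $\tau=\ind_{K'}^K\chi$. This representation is orthogonal, and every complex conjugation acts on it trivially or as a reflection. At $w$ it acts as a reflection, so $\det\tau$ cuts out a quadratic extension $K''/K$. Then $\tau=\ind_{K''}^K\chi''$ for a character $\chi''$ which is even at all real places. By Lemma \ref{lem:relation} and (C1) for $K''$,
$$
c_{K'}(\chi)\;=\;c_{K''}(1)\;=\;c_K(1+\det\tau)\;=\;c_K(\tau).
$$
The left side is $c_K(\ind_{K'}^K1)\,\omega_{w'}$ and the right side is $c_K(\ind_{K'}^K1)\,\omega_w$. This is (C2).

Now let $\ell$ be odd, and let $\chi$ be a character of $K$ which is odd exactly at $w$. Comparing the decomposition of $\ind1$ with its twist by $\chi$ gives
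\begin{equation}\label{eq:ellpower}
\omega_{w'}^\ell\;=\;\omega_w^\ell .
\end{equation}
For a second relation choose $a\in K'^\times$ which is negative at exactly two real places, both above $w$. We also require that $a$ is a uniformizer at one place split over $K$ and a unit at the conjugate places. The square roots of the conjugates of $a$ then generate a Galois extension $L/K$ with group $\{\pm1\}^\ell\rtimes C$, where $C$ is cyclic of order $\ell$.

The non-normal field $K_1=L^C$ is accessible. It has no real place above $w$, since the complex conjugations above $w$ are non-trivial and $C$ has odd order. Hence
\begin{equation}\label{eq:noreal}
c_{K_1}(\chi_{K_1})\;=\;c_{K_1}(1).
\end{equation}
Let $\xi_I$, for $I\subseteq\{1,\dots,\ell\}$, be the characters of $\{\pm1\}^\ell$, and let $\delta$ be the quadratic character of $K$ attached to $N_{K'/K}\,a$. Then
$$
\ind_{K_1}^K1\;=\;1+\delta+\sum_I\ind_{K'}^K\xi_I,
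$$
where $I$ runs through representatives of the $C$-orbits of non-empty proper subsets. The characters $1$ and $\delta$ are even at $w$. The pairs consisting of a representative $I$ and a place of $K'$ above $w$ correspond bijectively to the $2^\ell-2$ non-empty proper subsets. So $\xi_I$ is odd at the given place for $2^{\ell-1}$ pairs, and even for $2^{\ell-1}-2$ pairs. Twisting by $\chi$ reverses all these signs. By Lemma \ref{lem:relation} and \eqref{eq:noreal} we get $\omega_w^2\,\omega_{w'}^{-2}=1$. Together with \eqref{eq:ellpower} this gives (C2).
\end{proof}

\subsection{The global period relation}

We use Brauer's theorem in dimension zero \cite[Proposition 1.5]{Del73}. It says that a virtual representation of dimension $0$ of a finite group is an integral combination of representations $\ind_H(\chi-1)$, with $H$ nilpotent and $\chi$ a character.

\begin{theorem}\label{thm:coherent}
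For every special field $K$ the extension $K/F$ is coherent.
\end{theorem}

\begin{proof}
We first treat a good field $F_1\subseteq F'$. Apply Brauer's theorem in dimension zero to the virtual representation $\ind_{F_1}^F1-[F_1:F]\cdot1$ of $\Gal(F'/F)$. The fields which occur are good and the characters are totally even. So Lemma \ref{lem:relation} gives $c_{F_1}(1)=c_F(1)^{[F_1:F]}$, which is (C1).

For $v\mid\infty$ let $\omega'_v$ be the common value of $\omega_{w'}$ at the places $w'\mid v$ of $F'$. By Proposition \ref{prop:cyclic} it is also the value at all places above $v$ of every subfield over which $F'$ is solvable. Write $1=\sum n_i\ind_{F_i}^F\chi_i$, with $F'/F_i$ nilpotent and $\chi_i$ a character of $\Gal(F'/F_i)$. Compare this relation with its twist by a character of $F$ which is odd exactly at $v$. We find
$$
\omega_v\;=\;(\omega'_v)^{\sum n_i[F_i:F]}\;=\;\omega'_v ,
$$
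which gives (C2).

Now let $K_0\subseteq K\subseteq L$ be as in the definition of a special field. By the first part and Proposition \ref{prop:cyclic}, $K_0/F$ is coherent. It remains to treat $K/K_0$. For $K'$ as in \eqref{eq:special}, both $K'/K$ and $K'/K_0$ are coherent. Every real place of $K$ lies below a real place of $K'$, so (C2) holds for $K/K_0$. Consequently there is an $e\in\mathcal P$ with
$$
c_K(\tau)\;=\;e^{\dim\tau}\,c_{K_0}(\ind_K^{K_0}\tau)\qquad\text{for all }\tau.
$$
Taking $\tau=\ind_{K'}^K1$ gives $e^{[K':K]}=1$.

Let $J\not\subseteq L$ be a totally imaginary quadratic extension of $K_0$, and take $\tau=\ind_{KJ}^K1$. Since $KJ/K$ and $J/K_0$ are coherent,
$$
e^2\;=\;c_{KJ}(1)\big/c_J(1)^{[KJ:J]}.
$$
All fields between $J$ and $LJ$ are special and have no real place. So Brauer's theorem in dimension zero for $\Gal(LJ/J)$ and Lemma \ref{lem:relation} give $e^2=1$. As $[K':K]$ is odd, $e=1$.
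\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
A primitive $\Pi$ has no self-twist, so it determines $\eta$. In the notation of Theorem \ref{thm:JST} we put
$$
\Omega(\Pi)=\Omega(\Pi,\eta,1),\qquad\omega_v(\Pi)=\Omega(\Pi,\eta,s_v)/\Omega(\Pi,\eta,1).
$$
Write $\rho$ as in \eqref{eq:decomp}, and let $\xi$ be a finite order character of $F$ of signature $\sgn^j$. By Proposition \ref{prop:factor} and Theorem \ref{thm:coherent},
$$
\Omega_{K_i}(\sgn^j\chi_{i,\infty})\;=\;c_F(\xi\otimes\ind_{K_i}^F\chi_i).
$$
Raise \eqref{eq:overK} for $(K_i,\chi_i)$ to the power $n_i$ and multiply over $i$. This is permitted as long as no factor with $n_i<0$ vanishes, and in particular at all non-central critical points. We obtain
$$
L(\tfrac12+j,\Pi\otimes\rho)\;\sim\;(2\pi i)^{jnr_F\dim\rho}\;\GG(\det\rho)^n\;c_F(\xi\otimes\rho).
$$
Since $d_v(\xi\otimes\rho)=d_v(j,\rho)$, this is the asserted equivariance. The quotient \eqref{eq:main} is thus fixed by $\Aut(\CC/\QQ(\Pi,\rho))$, and so lies in $\QQ(\Pi,\rho)$.
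\end{proof}

\section{Deligne's Conjecture}

Suppose that $F=\QQ$, and that $\Pi$ corresponds to a motive $M$ of rank $2n$ with Deligne periods $c^\pm(M)$. Let $d^\pm$ be the dimensions of the eigenspaces of complex conjugation on $\rho$. The determinant which defines the period of $M\otimes\rho$ splits into $d^+$ blocks for one sign and $d^-$ blocks for the other. The determinant of the Artin motive is a Gauss sum \cite[section 6]{Del79}. Deligne's Conjecture for $M\otimes\rho$ at a critical integer $m$ therefore reads
\begin{equation}\label{eq:deligne}
L(m,M\otimes\rho)\;\sim\;(2\pi i)^{mn\dim\rho}\;\GG(\det\rho)^n\;c^{\epsilon}(M)^{d^+}c^{-\epsilon}(M)^{d^-},\qquad\epsilon=(-1)^m.
\end{equation}
By Theorem \ref{thm:A} this holds for all admissible $\rho$ and all non-central critical $m$, once it is known for $\rho=1$ at two non-central critical integers of opposite parity. Here is a case in which that input is available.

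\begin{corollary}\label{cor:sym}
Let $\varphi$ be an elliptic newform of weight $k\geq5$ without complex multiplication, and let $M$ be the $(2n-1)$-st symmetric power of its motive. Then \eqref{eq:deligne} holds for every admissible Artin representation $\rho$ of $G_\QQ$ and every non-central critical integer $m$.
\end{corollary}

\begin{proof}
By Newton and Thorne \cite{NT} there is a regular algebraic cuspidal $\Pi$ with $L(\frac12+s,\Pi)=L(s,M)$. It is primitive, because the Zariski closure of the image of the Galois representation of $\varphi$ contains $\mathrm{SL}_2$. After a twist, the partial exterior square $L$-function of $\Pi$ is the product of the zeta function and of $L$-functions of even symmetric powers of $\varphi$. The latter do not vanish at $s=1$ by \cite{NT,JS76}, so $\Pi$ has a Shalika model.

There are $k-1\geq4$ consecutive critical integers, so non-central ones of both parities exist. At these Chen \cite[Theorem A]{Chen} proved \eqref{eq:deligne} for $\rho=1$. Hence $\Omega(\Pi)\sim c^+(M)$ and $\Omega(\Pi)\,\omega_\infty(\Pi)\sim c^-(M)$, and Theorem \ref{thm:A} gives the claim.
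\end{proof}

The ramified Euler factors in \eqref{eq:deligne} are those of section \ref{sec:L}. To the right of the centre they are finite, non-zero and equivariant \cite[Lemme 4.6]{Clo}, so there the corollary also holds with any finite set of Euler factors removed.

\end{document}
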